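\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ccal}{\mathscr{C}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Scal}{\mathscr{S}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\ach}{\widehat{\mathrm{ch}}}

\begin{document}

\title{Gaps between perfect powers beyond the product of the heights}
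\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lower bounds for linear forms in logarithms involve the product of the heights, where the conjectures of Lang--Waldschmidt and Vojta predict their sum. We obtain a power saving on the product for pairs of integers that are very close to each other. For instance, if $x^p-y^q$ is non-zero and bounded, with $p,q\ge2$, then $\log x^p\ll(\log x\log y)^{2/3+\epsilon}$, while Baker's theory gives the exponent $1$. It follows that $pq^2\ll(\log x)^{1+\epsilon}$ and that Pillai's conjecture holds in the range $\log x^p\le (pq)^{2-\epsilon}$. We also treat any number of logarithms, and all the results are effective. The proof applies the arithmetic Bogomolov inequality to a vector bundle on a Kummer cover of the line, whose extension classes are made highly divisible by means of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

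\subsection{The product of the heights}
Throughout, $b$ and $c$ are distinct positive integers, and
\begin{equation}\label{EqnHL}
a=c-b,\qquad H=\log\max\{b,c\},\qquad L=\log(3|a|).
\end{equation}
We write $\log^*t=\log\max\{e,t\}$. Suppose that
\begin{equation}\label{EqnProducts}
c=x_1^{e_1}\cdots x_r^{e_r},\qquad b=y_1^{f_1}\cdots y_r^{f_r}
\end{equation}
with integers $x_i,y_i\ge2$ and $e_i,f_i\ge 0$, and put
$$
\Omega_c=\prod_i\log^*x_i,\qquad \Omega_b=\prod_i\log^*y_i,\qquad \Omega=\Omega_b\Omega_c .
$$
How large can $b$ and $c$ be if they are close to each other? Vojta's conjecture with truncated counting functions on $\Pro^1$, that is, the $abc$ conjecture, predicts
\begin{equation}\label{EqnSum}
H\ll L+\sum_i(\log x_i+\log y_i).
\end{equation}
So does the conjecture of Lang and Waldschmidt \cite{Lang}. The theory of linear forms in logarithms \cite{Matveev} yields
\begin{equation}\label{EqnBaker}
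H\ll_r L+\Omega\log^*\Omega .
\end{equation}

The distance between the sum in \eqref{EqnSum} and the product in \eqref{EqnBaker} is a central difficulty of the subject. It is clearly visible in Pasten's work \cite{PastenVojta} on Vojta's conjecture with truncated counting functions. The product of the heights is what makes his unconditional inequality nearly exponential in the truncated counting function, and he shows that the Lang--Waldschmidt conjecture would make it linear.

In this article we lower the exponent of $\Omega$ from $1$ to $2/3+\epsilon$ when the gap $|c-b|$ is small. As far as we know, this is the first power saving on the product of the heights that holds for arbitrary bases, even for two logarithms and a bounded gap. The main result is Theorem \ref{ThmMain}, on two logarithms, and Theorem \ref{ThmSeveral} allows any number of them. Both come from a counting statement, Theorem \ref{ThmCount}. We do not reach \eqref{EqnSum}; the limits of the method are discussed in Section \ref{SecRemarks}.

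All constants in this article are effectively computable.

\subsection{Gaps between perfect powers}

\begin{theorem}\label{ThmMain}
Let $A,B$ be positive integers and let $\epsilon>0$. There is $\kappa=\kappa(A,B,\epsilon)>0$ with the following property. Let $x,y,p,q\ge2$ be integers with $Ax^p\ne By^q$, and put
$$
X=\max\{Ax^p,By^q\},\qquad T=\frac{\log X}{pq}.
$$
Then
$$
|Ax^p-By^q|\ \ge\ \frac13\,X^{\kappa/(1+T)^{2+\epsilon}} .
$$
\end{theorem}

When the two terms have comparable size, $T$ has the order of each of the quantities $(\log x)/q$, $(\log y)/p$ and $(\log x\log y)/\log X$. The bounds for two logarithms \cite{LMN} give a gap of size $X^{1/2}$ when $T$ is below a small constant, and they are weaker than the trivial bound when $T$ is large. Thus they give $H\ll L+\log x\log y$ for $c=x^p$ and $b=y^q$. Theorem \ref{ThmMain} remains non-trivial up to $T=(\log X)^{1/2-\epsilon}$, and it has the following consequence.

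\begin{corollary}\label{CoroProduct}
Let $\epsilon>0$. If $c=x^p$ and $b=y^q$ are distinct, with $x,y,p,q\ge2$, then
$$
H\ll_\epsilon L+L^{1/3}(\log x\log y)^{2/3+\epsilon}.
$$
\end{corollary}

For a bounded gap this gives $H\ll(\log xy)^{4/3+\epsilon}$. The classical exponent is $2$, and the exponent predicted by \eqref{EqnSum} is $1$.

\subsection{Application: Pillai's conjecture}
Fix positive integers $A,B$ and an integer $k\neq0$. Pillai conjectured that
\begin{equation}\label{EqnPillai}
Ax^p-By^q=k,\qquad x,y,p,q\ge2,
\end{equation}
has only finitely many solutions with $(p,q)\ne(2,2)$. For $A=B=|k|=1$ this is a theorem of Tijdeman \cite{Tijdeman}. For $A=B=1$ it is open for every other value of $|k|$, and it is known when one of the four unknowns is fixed. See \cite{ShoreyTijdeman, Waldschmidt}.

\begin{corollary}\label{CoroPillai}
Let $0<\epsilon<1$. The solutions of \eqref{EqnPillai} satisfy
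$$
pq^2\ll(\log x)^{1+\epsilon}\qquad\mbox{and}\qquad p^2q\ll(\log y)^{1+\epsilon},
$$
with constants depending only on $A,B,k,\epsilon$. Only finitely many solutions satisfy $\log x^p\le(pq)^{2-\epsilon}$, and they can be effectively bounded.
\end{corollary}

Linear forms in two logarithms give $q\ll\log x$ and $p\ll\log y$, hence finiteness when $\log x^p$ is at most a small constant times $pq$. Note that those estimates bound each exponent in terms of the \emph{other} base, whereas Corollary \ref{CoroPillai} bounds both exponents in terms of either base.

\subsection{Any number of logarithms}

\begin{theorem}\label{ThmSeveral}
Let $r\ge1$ and $\epsilon>0$. For $b\ne c$ as in \eqref{EqnProducts} we have
$$
H\ll_{r,\epsilon} L\cdot\left(\Omega_b+\Omega_c+\Omega^{2/3}\right)^{1+\epsilon}.
$$
\end{theorem}

The terms $\Omega_b$ and $\Omega_c$ cannot be omitted, as one sees from $c=2^e$ and $b=y_1=2^e-1$.

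Let us restate this in the language of \cite{PastenVojta}. Suppose that $b,c$ are coprime and that each has at most $r$ prime factors. For the point $c/b\in\Pro^1(\Q)$, the height is $H$, the counting function of the divisor $[1]$ is $N=\log|a|$, and the truncated counting function of $[0]+[\infty]$ is $N^{(1)}=\log\mathrm{rad}(bc)$. Then
$$
H\ll_{r,\epsilon}(1+N)\left(N^{(1)}\right)^{4r/3+\epsilon}.
$$
For bounded $N$, the exponent of $N^{(1)}$ coming from \eqref{EqnBaker} is $2r+\epsilon$.

\subsection{Comparison with other results}
The recent subexponential bounds for the $abc$ conjecture, due to Pasten \cite{PastenInv, PastenBound} and Zhang \cite{Zhang}, address other aspects: the number of primes with a large exponent, and the size of the primes at which approximation takes place. For two fixed exponents, the classical route to \eqref{EqnPillai} goes through Thue or unit equations, and the bounds involve a regulator; see \cite{PastenMordell} for the case of squares and cubes. A regulator also appears in the classical treatment of $x^p-y^2$ for fixed $x$, namely that of $\Q(\sqrt x)$, for which the general bound is of size $x^{1/2+o(1)}$. Theorem \ref{ThmMain} has $(\log x)^{2+\epsilon}$ in its place. For special bases $x$ the hypergeometric method gives much stronger results \cite{Beukers, BauerBennett}. Finally, Chudnovsky \cite{Chudnovsky26} has obtained the optimal exponent for linear forms in $1$ and logarithms of fixed rational numbers. His constant is ineffective, so that result gives no information on the dependence on the heights.

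\subsection{Nearly rational fractional powers}
By a \emph{surd} we mean a real number $n^{1/k}$, with $n,k$ positive integers. Given a surd $\Theta$, we say that a pair $(\beta,\gamma)\in\Q^2$ is \emph{$\Theta$-rational} for $(b,c)$ if there is a factorization
\begin{equation}\label{EqnTheta}
c^\gamma b^{-\beta}=\xi\theta
\end{equation}
where $\xi\in\Q_{>0}$ and both $\Theta\theta$ and $\Theta/\theta$ are algebraic integers. For example, if $c=x^p$ and $b=y^q$, all pairs $(j/q,i/p)$ are $1$-rational. The next theorem says that close integers have few such pairs.

\begin{theorem}\label{ThmCount}
Let $0<\epsilon<1/2$ and $\Theta_0\ge1$. There is $Z_0=Z_0(\epsilon,\Theta_0)$ with the following property. Suppose that $Z=H/L\ge Z_0$, put $s=Z^\epsilon/H$, and let $\Theta\le\Theta_0$ be a surd. Let $\Pcal$ be a set of $\Theta$-rational pairs $(\beta,\gamma)$ for $(b,c)$ with
$$
s\le\beta,\gamma\le1-s,\qquad s\le|\gamma-\beta|\le1/L,
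$$
such that any two of them differ by at least $s$ in some coordinate. Then $\#\Pcal<Z^{1/2+\epsilon}$.
\end{theorem}

The exponent $1$ in place of $1/2$ would only recover the product of the heights.

\subsection{About the proofs}
Suppose that $\Pcal$ is large. By the box principle, many of the numbers $\xi$ in \eqref{EqnTheta} are close to fractions with one small denominator. We show that such a simultaneous approximation cannot coexist with the much better approximation $c/b\approx1$. This is a form of the Thue--Siegel principle, in the spirit of Bombieri \cite{Bombieri}. The idea of obtaining the first approximation by selecting among many fractional powers is taken from \cite{PastenBound}, which builds on \cite{Zhang}. There one uses powers of a single quotient, which corresponds to $\beta=\gamma$. Our gain comes from letting $\beta$ and $\gamma$ vary independently.

A pair with $\beta\neq\gamma$ defines a class in $H^1(C,\Ocal_C)$ for a Kummer cover $C$ of $\Pro^1$. These classes and the simultaneous approximation define a semistable vector bundle, to which we apply the arithmetic Bogomolov inequality. Using that inequality to bound extension classes from below is an idea of Soul\'e \cite{Soule}, who followed Mumford's proof of the vanishing theorem on surfaces.

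Applied directly, the inequality has an error term that exceeds the gain from the box principle. We cancel this error by showing that, on a suitable cover, each class is divisible by $\ell^{1/\ell}$ for half of the primes $\ell$ in a long range. This is an explicit instance of the divisibility of coherent cohomology on covers studied by Bhatt \cite{Bhatt}. Its role resembles that of the common factors of Pad\'e coefficients in \cite{Chudnovsky83}.

Section \ref{SecPrelim} has the tools from Arakelov geometry and prime number theory. The bundle is constructed in Section \ref{SecBundle}. Theorem \ref{ThmCount} is proved in Section \ref{SecCount}, and the other results in Section \ref{SecApplications}.

\section{Preliminaries}\label{SecPrelim}

\subsection{The Bogomolov inequality on arithmetic surfaces}
Let $K$ be a number field and let $\Ccal$ be a regular projective arithmetic surface over $O_K$, with geometrically connected generic fibre $C$. The set $\Ccal(\C)$ has one component for each embedding of $K$. Metrics are smooth and invariant under complex conjugation. We use the arithmetic characteristic classes of \cite{GS90}, and we identify classes of codimension $2$ with their degrees. The following theorem goes back to Miyaoka; see Moriwaki \cite{Moriwaki} and Soul\'e \cite{Soule}.

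\begin{theorem}\label{ThmBog}
If $\overline\Ecal$ is a hermitian vector bundle of rank $m+1$ on $\Ccal$ which is semistable on $C_{\overline K}$, then
$$
\ach_2(\overline\Ecal)\le\frac{\widehat c_1(\overline\Ecal)^2}{2(m+1)} .
$$
\end{theorem}

We will use it in the following form.

\begin{lemma}\label{LemmaBog}
Let $\overline S$ be a hermitian $O_K$-module of rank $m$ with pull-back $\overline\Scal$ to $\Ccal$, and let $\overline\Lcal$ be a hermitian line bundle on $\Ccal$. Let $\Scal\to\Ecal\to\Lcal$ be a complex of vector bundles. Assume that it contains a short exact sequence as a subcomplex, with quotient
$$
0\to\Lcal(-D')|_D\to\Lcal|_D,
$$
where $D,D'$ are effective divisors which are disjoint on $C$, and the last map is the natural one. Assume also that $\Ecal$ is semistable on $C_{\overline K}$. Let $j$ be a smooth splitting of $\Ecal\to\Lcal$ over $\Ccal(\C)$, compatible with complex conjugation. Then
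$$
\frac{m}{2(m+1)}\,\overline\Lcal^2\le\frac{\deg\Lcal_C}{m+1}\,\adeg\overline S+(D\cdot D')+c_0\|\bar\partial j\|^2 .
$$
Here $c_0$ is an absolute constant, and $\|\bar\partial j\|$ is the $L^2$-norm on $\Ccal(\C)$ of this $(0,1)$-form with values in $\mathrm{Hom}(\overline\Lcal,\overline\Scal)$.
\end{lemma}

\begin{proof}
The complex is a short exact sequence on $C$. Give $\Ecal$ the metric for which $\Scal\oplus j(\Lcal)$ is an orthogonal sum. For a complex that is exact on the generic fibre, the alternating sum of the arithmetic Chern characters is the sum of a Chern character with supports in the closed fibres and a Bott--Chern term; see \cite[Section 2]{GS92}.

The first term only depends on the complex up to quasi-isomorphism. Our complex is quasi-isomorphic to the Koszul complex of $D$ and $D'$ tensored with $\Lcal$, whose Chern character is the zero-cycle $D\cdot D'$. The metrics on $\Scal$ and $\Lcal$ are induced by that of $\Ecal$, and the second fundamental form is $B=\bar\partial j$. So the Bott--Chern class has no component of degree $0$, and its component of type $(1,1)$ is a universal multiple of $\mathrm{tr}(B^*\wedge B)$; see \cite{BottChern, Moriwaki, Soule}. Since $\ach_2(\overline\Scal)=0$, we get
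$$
\widehat c_1(\overline\Ecal)^2=\overline\Lcal^2+2\deg(\Lcal_C)\,\adeg\overline S,\qquad
\ach_2(\overline\Ecal)\ge\tfrac12\overline\Lcal^2-(D\cdot D')-c_0\|\bar\partial j\|^2 .
$$
Now apply Theorem \ref{ThmBog}.
\end{proof}

\subsection{Fractional parts along the primes}
The letter $\ell$ always denotes a prime. For real $\vartheta$ we let $\{\vartheta\}$ be its fractional part and $\|\vartheta\|$ its distance to $\Z$, and we put $\psi(\vartheta)=\{\vartheta\}-1/2$.

\begin{lemma}\label{LemmaPrimes}
For each $\eta>0$ there is $\rho\in(0,1)$ such that, for all $\vartheta\in\R\smallsetminus\Z$ and all $P_2\ge P_1\ge1/\|\vartheta\|$,
$$
\Bigg|\sum_{P_1\le\ell\le P_2}\psi(\ell\vartheta)\frac{\log\ell}{\ell}\Bigg|+
\sum_{\substack{P_1\le\ell\le P_2\\ \|\ell\vartheta\|\le\rho}}\frac{\log\ell}{\ell}
\ \le\ \eta\log\frac{P_2}{P_1}+O_\eta(1).
$$
\end{lemma}

\begin{proof}
Let $\eta$ be small and $\rho=\eta^2$. Cut the range into intervals $(P,2P]$ with $P=2^iP_1$. Each has total weight $O(1)$. It suffices to show that both sums are $O(\eta)$ on all but $O_\eta(1)$ of these intervals, and then to rescale $\eta$.

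We first recall a standard fact. If $\sum_{P<\ell\le2P}e^{2\pi i\ell\vartheta}(\log\ell)/\ell$ has modulus at least $\eta'$ and $P$ is large in terms of $\eta'$, then $\vartheta$ is within $O_{\eta'}(1/P)$ of a fraction with denominator $O_{\eta'}(1)$. Indeed, by Vinogradov's estimate \cite[Chapter 25]{Davenport} the sum is $o(1)$ unless $\vartheta=u/v+\zeta$ with $u,v$ coprime and $v,P|\zeta|\le(\log P)^{10}$. In that case the prime number theorem for progressions \cite[Chapter 20]{Davenport} bounds it by
$$
O\left(\frac{\sqrt v}{\varphi(v)}\min\left\{1,\frac1{P|\zeta|}\right\}\right)+o(1).
$$
The factor $\sqrt v$ accounts for a possible exceptional zero, so this is effective.

By this fact and the Erd\H{o}s--Tur\'an inequality, there is $Q=Q(\eta)$ such that for $P>2Q^3$ one of the following holds. Either the numbers $\ell\vartheta$ with $\ell\in(P,2P]$ have weighted discrepancy at most $\eta$ modulo $1$, or $\vartheta=u/v+\zeta$ with $u,v$ coprime, $1\le v\le Q$ and $P|\zeta|\le Q$. In the first case both sums are $O(\eta)$.

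In the second case $u/v$ does not depend on $P$, because distinct fractions with denominators at most $Q$ differ by at least $Q^{-2}$. After discarding $O_\eta(1)$ further intervals we may therefore assume $P|\zeta|\le\rho/(4Q)$. Then $v\ge2$, since $P\|\vartheta\|\ge1$. Moreover $\ell\vartheta$ is within $\rho/(2Q)$ of $\ell u/v\notin\Z$, so $\psi(\ell\vartheta)=\psi(\ell u/v)+O(\rho)$. As $P$ grows, the numbers $\ell u$ become equidistributed among the reduced classes modulo $v$, uniformly for $v\le Q$. The mean of $\psi(w/v)$ over these classes $w$ is $0$, by the symmetry $w\mapsto-w$. The proportion of them with $\|w/v\|\le2\rho$ is $0$ if $v<1/(2\rho)$. Otherwise it is $O(\rho+v^{-1/2})=O(\eta)$, by M\"obius inversion. So both sums are again $O(\eta)$ once $P$ is large in terms of $\eta$.
\end{proof}

\begin{lemma}\label{LemmaHalf}
Let $\eta>0$ and $0<\nu\le n<\mu$. Let $\alpha,\beta$ and $\gamma=\alpha+\beta$ be real numbers with $\|\alpha\|,\|\beta\|,\|\gamma\|\ge\mu$. Then
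$$
\sum_{\substack{1/\mu\le\ell\le1/n\\ \{\ell\beta\}\ge\{\ell\gamma\}+\ell\nu}}\frac{\log\ell}{\ell}\ \ge\ \Big(\frac12-\eta\Big)\log\frac\mu n-O_\eta(1).
$$
\end{lemma}

\begin{proof}
Let $\rho$ be given by Lemma \ref{LemmaPrimes} for $\eta/3$. We may assume $\rho/n\ge1/\mu$, and we only keep the primes $\ell\le\rho/n$. The number
$$
\{\ell\alpha\}+\{\ell\beta\}-\{\ell\gamma\}=\tfrac12+\psi(\ell\alpha)+\psi(\ell\beta)-\psi(\ell\gamma)
$$
is $0$ or $1$. If it is $1$ and $\|\ell\alpha\|>\rho$, then $\{\ell\beta\}-\{\ell\gamma\}=1-\{\ell\alpha\}>\rho\ge\ell\nu$. Sum with the weights $(\log\ell)/\ell$, and use Mertens's theorem and Lemma \ref{LemmaPrimes}.
\end{proof}

\section{A vector bundle on a Kummer cover}\label{SecBundle}

\subsection{The basic inequality}
Put $t_0=b/a$, so that $t_0+1=c/a$. Let $m\ge1$ and $0<\mu<1$. Let $\nu,\delta$ be positive rational numbers with $n=\nu+\delta<\mu$. For $1\le i\le m$ let $0<\beta_i<\gamma_i<1$ be rational, and put $\alpha_i=\gamma_i-\beta_i$. We make three assumptions.

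\begin{itemize}
\item[(H1)] We have $\log|t_0|\ge1+1/\mu$. For each $i$ we have $\mu\le\min\{\alpha_i,\beta_i\}<2\mu$ and $1-\gamma_i\ge\mu$. For $i\ne j$ we have $\max\{\|\beta_i-\beta_j\|,\|\gamma_i-\gamma_j\|\}\ge n$.
\item[(H2)] The pairs $(\beta_i,\gamma_i)$ are $\Theta$-rational for one surd $\Theta$, with factorizations $c^{\gamma_i}b^{-\beta_i}=\xi_i\theta_i$ as in \eqref{EqnTheta}.
\item[(H3)] There are integers $N\ge1$ and $Y_1,\dots,Y_m$ with $\Theta\,|t_0|^\nu\,|\xi_i-Y_i/N|\le(\mu/n)^{1/2}$ for all $i$.
\end{itemize}
Note that $\theta_i\le\Theta$, since $\Theta/\theta_i$ is an algebraic integer with a rational power. Define the surds
$$
\pi_i=\prod_{\substack{1/\mu\le\ell\le1/n\\ \{\ell\beta_i\}\ge\{\ell\gamma_i\}+\ell\nu}}\ell^{1/\ell},\qquad
\Pi=\prod_{1/\mu\le\ell\le1/n}\ell^{1/\ell},\qquad
\Xi=N\,\Theta\,\Pi\,|a|^{\nu+\max_i\alpha_i}.
$$

\begin{proposition}\label{PropKey}
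Under these assumptions we have, with an absolute implicit constant,
$$
\frac m{m+1}\Big(\nu\log|t_0|-\frac\delta2\log c\Big)\le\log\Xi+\frac{n}{\delta(m+1)}\sum_{i=1}^m\Big(\frac12\log\frac\mu n-\log\pi_i\Big)+O\Big(\frac{mn}\delta\Big).
$$
\end{proposition}

The rest of this section is devoted to the proof. The cover that we use has enormous degree, but this degree cancels from the final inequality.

\subsection{The cover and the extension classes}
Let $t$ be the coordinate on $\Pro^1$ and put $\tau=(at-b)/(bc)$. Thus
\begin{equation}\label{EqnTau}
\frac t{t_0}=1+c\tau,\qquad\frac{t+1}{t_0+1}=1+b\tau .
\end{equation}
Let $M$ be a common multiple of the denominators of $\nu,\delta,\beta_i,\gamma_i$ and of all primes $\ell\le1/n$. Let $K\subseteq\C$ be a number field containing the $M$-th roots of unity, the surd $\Theta$, and the $M$-th roots of $|a|$, $b$, $c$ and of these primes. Put
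$$
F=K\big(t^{1/M},(t+1)^{1/M},\tau^{1/M}\big),\qquad d=[F:\Q(t)]=M^3[K:\Q].
$$
This is the function field of a smooth, projective, geometrically connected curve $C$, which is Galois over $\Pro^1_K$ with group $G=(\Z/M)^3$. Fractional powers of $t$, $t+1$ and $\tau$ are formed with the chosen $M$-th roots. We define
$$
w_i=(t+1)^{\gamma_i}t^{-\beta_i}\in F .
$$
Let $R_0$, $R_1$, $R_{01}$ be the integral closures in $F$ of $\Z[t]$, $\Z[1/t]$, $\Z[t,1/t]$. Then $w_i\in R_{01}$, and we regard $w_i$ as a \v Cech cocycle. The next lemma says that its class is divisible by $\pi_i$.

\begin{lemma}\label{LemmaFrob}
We can write $w_i=f_i+g_i+\pi_ih_i$ with $f_i\in R_0$, $g_i\in t^{-\nu}R_1$ and $h_i\in R_{01}$.
\end{lemma}

\begin{proof}
We drop the index $i$. The factors $\ell^{1/\ell}$ of $\pi$ are pairwise coprime in $O_K$. So it suffices to show that $w$ is divisible by each of them in the $O_K$-module $R_{01}/(R_0+t^{-\nu}R_1)$.

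The $\ell$-th power of $(t+1)^{1/\ell}-t^{1/\ell}-1$ lies in $\ell R_0$. As $R_0$ is integrally closed,
$$
(t+1)^{1/\ell}\equiv t^{1/\ell}+1\pmod{\ell^{1/\ell}R_0}.
$$
With $k=\lfloor\ell\gamma\rfloor$ we deduce
$$
w\equiv\sum_{j=0}^k\binom kj(t+1)^{\gamma-k/\ell}\,t^{j/\ell-\beta}\pmod{\ell^{1/\ell}R_{01}}.
$$
The terms with $j\ge\ell\beta$ lie in $R_0$. For the others, the condition on $\ell$ in the definition of $\pi$ gives
$$
k-j\ge\lfloor\ell\gamma\rfloor-\lfloor\ell\beta\rfloor=\ell\alpha+\{\ell\beta\}-\{\ell\gamma\}\ge\ell(\alpha+\nu).
$$
Such a term is an integer multiple of $(1+1/t)^{\gamma-k/\ell}\,t^{\alpha-(k-j)/\ell}$, so it lies in $t^{-\nu}R_1$.
\end{proof}

\subsection{Construction of the bundle}
Let $\Ccal$ be a regular projective model of $C$ over $O_K$ on which $t$ and $\tau$ define morphisms to $\Pro^1_\Z$. It is covered by the open sets $U_0=\{t\ne\infty\}$ and $U_1=\{t\ne0\}$. Let $D_\infty$ be the divisor of poles of $t^\nu$, and let $D$ be the divisor of zeros of $\tau^\delta$. Put
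$$
\Lcal=\Ocal(D_\infty+D).
$$

Let $e_0,\dots,e_m$ be the standard basis of $F^{m+1}$ and let $\Scal=\bigoplus_{i\ge1}\Ocal\cdot\pi_ie_i$. We define a vector bundle $\Ecal_0\subseteq F^{m+1}$ by
$$
\Ecal_0=\Scal\oplus\Ocal\cdot\Big(e_0+\sum_if_ie_i\Big)\ \mbox{ on }U_0,\qquad
\Ecal_0=\Scal\oplus\Ocal\cdot t^\nu\Big(e_0+\sum_i(w_i-g_i)e_i\Big)\ \mbox{ on }U_1 .
$$
The two descriptions agree on $U_0\cap U_1$ by Lemma \ref{LemmaFrob}. The coefficient of $e_0$ gives an exact sequence
\begin{equation}\label{EqnE0}
0\to\Scal\to\Ecal_0\to\Ocal(D_\infty)\to0 .
\end{equation}

The simultaneous approximation enters through the vector
$$
\sigma=e_0+\sum_iz_iw_ie_i,\qquad z_i=\frac{Y_i}{N\xi_i}\in\Q .
$$
After blowing up $\Ccal$, we may assume that the coordinates of $\sigma$ in each of the two bases above define a morphism to $\Pro^m$. Then $\Mcal=\Ecal_0\cap F\sigma$ is a line subbundle of $\Ecal_0$. By \eqref{EqnE0} we have $\Mcal=\Ocal(D_\infty-D')\cdot\sigma$ for an effective divisor $D'$.

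\begin{lemma}\label{LemmaDen}
The divisors $D$ and $D'$ are disjoint on $C$, and $(D\cdot D')\le d\,\delta\log\Xi$.
\end{lemma}

\begin{proof}
We first show that $D'\le\dv(\Xi)$ near each point of $D$. Work in the local ring $\Ocal$ of such a point, and write $\sim$ for equality up to a unit. The function $\tau$ lies in the maximal ideal and $\Ocal$ is normal. So \eqref{EqnTau} gives $t\sim t_0$ and
$$
w_i\sim c^{\gamma_i}b^{-\beta_i}|a|^{-\alpha_i},\qquad\mbox{hence}\qquad N\Theta|a|^{\alpha_i}z_iw_i\sim Y_i\cdot\Theta\theta_i\in\Ocal .
$$
If the point lies in $U_0$, then $\Xi(z_iw_i-f_i)\in\Pi\Ocal\subseteq\pi_i\Ocal$, so $\Xi\sigma\in\Ecal_0$. Otherwise $1/t_0$ lies in the maximal ideal, so $c\sim b$ and $|a|^{\alpha_i}w_i\in\Ocal$. We also have $|a|^\nu t^\nu\sim b^\nu$ and $t^\nu g_i\in\Ocal$. Therefore $\Xi t^\nu((z_i-1)w_i+g_i)\in\Pi\Ocal$, and $\Xi t^\nu\sigma\in\Ecal_0$. In both cases $D'\le\dv(\Xi)$ at the point.

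Thus every component of $D'$ that meets $D$ is vertical, with multiplicity at most its multiplicity in $\dv(\Xi)$. The divisor $D=\delta\cdot\tau^*[0]$ has non-negative degree on every vertical curve. Hence $(D\cdot D')\le(D\cdot\dv(\Xi))=d\,\delta\log\Xi$, as all conjugates of $\Xi$ have modulus $\Xi$.
\end{proof}

We now set
$$
\Ecal=\Ecal_0+\Mcal(D)\subseteq F^{m+1}.
$$
This is a vector bundle, because $\Mcal$ is a subbundle of $\Ecal_0$. The coefficient of $e_0$ gives a complex $\Scal\to\Ecal\to\Lcal$. It contains \eqref{EqnE0}, with quotient $0\to\Lcal(-D')|_D\to\Lcal|_D$, as required in Lemma \ref{LemmaBog}.

Let $E$ be the bundle induced by $\Ecal$ on $C_{\overline K}$. A local basis of $E$ consists of $e_1,\dots,e_m$ together with
\begin{equation}\label{EqnBases}
t^\nu\Big(e_0+\sum_iw_ie_i\Big)\ \mbox{ over }t=\infty,\qquad
\tau^{-\delta}\sigma\ \mbox{ over }t=t_0,\qquad
e_0\ \mbox{ elsewhere}.
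\end{equation}

\subsection{Semistability}

\begin{lemma}\label{LemmaSS}
The bundle $E$ is semistable.
\end{lemma}

\begin{proof}
In this proof, degrees on $C_{\overline K}$ are divided by $\#G$, and orders of vanishing are divided by the ramification index over $\Pro^1$. With this convention $\deg\Lcal_C=n$, and $E$ has slope $n/(m+1)$. A $G$-invariant effective divisor of degree less than $n$ has order less than $n$ at every point.

Let $G$ act semilinearly on the generic fibre of $E$, fixing the vectors $e_0$ and $w_ie_i$. By \eqref{EqnBases} this action preserves $E$. Suppose that $E$ is not semistable, and let $V$ be the last quotient in its Harder--Narasimhan filtration. Then $V$ is $G$-equivariant and has slope less than $n/(m+1)$. In particular $\deg V<n$.

Let $v_i$ be the image of $e_i$ in $V$. We claim that the global sections $v_1,\dots,v_m$ span $V$ generically. Otherwise the subbundle $V'$ that they span has degree at least $0$, and $V/V'$ is a non-zero locally free quotient of $\Lcal_C$. This would give $\deg V\ge n$.

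Choose a generic basis $(v_i)_{i\in I}$ with $I\subseteq\{1,\dots,m\}$. The divisor $W$ of $\bigwedge_{i\in I}v_i$ is effective and $G$-invariant, of degree less than $n$. Fix $i\in I$, and let $\phi:E\to\Ocal(W)$ be the coefficient of $v_i$. Since the vectors $v_0$ and $w_jv_j$ are invariant,
$$
\phi(e_0)\in w_i\,\overline K(t),\qquad\phi(e_j)\in(w_i/w_j)\,\overline K(t)\quad(j\ge1).
$$

Suppose that $\phi(e_j)\ne0$ for some $j\ge1$ with $j\ne i$. By Cramer's rule its divisor is the difference of two invariant effective divisors of degree less than $n$. So its orders lie in $(-n,n)$. Over $t=0$ and $t=-1$ these orders are congruent modulo $1$ to $\beta_j-\beta_i$ and $\gamma_i-\gamma_j$, respectively. This contradicts (H1). Hence $\phi(e_j)=0$ for all such $j$.

Write $\phi(e_0)=-w_iR$ with $R\in\overline K(t)$. Over finite values of $t$ we have $e_0\in E$, so $w_iR$ has order greater than $-n$ there. Over $t=\infty$ we have $e_0+\sum_jw_je_j\in E$, so $w_i(1-R)$ has order greater than $-n$ there. Using (H1) and $n<\mu$, we obtain
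$$
\ord_0R>\beta_i-n>0,\qquad\ord_{-1}R>-\gamma_i-n>-1,\qquad\ord_\infty(1-R)>\alpha_i-n>0,
$$
and $\ord R>-1$ at all other points. So $R$ has no poles on $\Pro^1$, while $R(0)=0$ and $R(\infty)=1$. This is a contradiction.
\end{proof}

\subsection{Metrics}
On $S=\bigoplus_iO_K\cdot\pi_ie_i$ we take the $e_i$ to be orthogonal, with $\|e_i\|^2=n/\mu$ at every embedding. Since $\deg\Lcal_C=nM^3$,
\begin{equation}\label{EqnDegS}
\deg(\Lcal_C)\,\adeg\overline S=d\,n\sum_i\Big(\frac12\log\frac\mu n-\log\pi_i\Big).
\end{equation}
On $\Lcal$ we take $\|1\|=e^{-\Gamma}$, where $\Gamma=\nu\Gamma_\infty+\delta\Gamma_0$ and
$$
\Gamma_\infty=\tfrac12\log(1+|t|^2),\qquad\Gamma_0=\tfrac12\log(1+|c\tau|^{-2})=\tfrac12\log(1+|t/t_0-1|^{-2}).
$$

\begin{lemma}\label{LemmaL2}
We have $\overline\Lcal^2\ge d\,(2\nu\delta\log|t_0|-\delta^2\log c)$.
\end{lemma}

\begin{proof}
The class of $\overline\Lcal$ is $\nu\overline A_\infty+\delta\overline A_0$, where $\overline A_\infty=(t^*[\infty],\Gamma_\infty)$ and $\overline A_0=(\tau^*[0],\Gamma_0)$. Both are pulled back from $\Pro^1_\Z$ by morphisms of degree $d$. On $\Pro^1_\Z$ the two self-intersections are $\frac12$ and $\frac12-\log c$. So $\overline A_\infty^2\ge0$ and $\overline A_0^2\ge-d\log c$.

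Next, $\overline A_\infty$ has non-negative curvature and non-negative degree on vertical curves, and $\Gamma_0\ge0$. So $\overline A_\infty\cdot\overline A_0$ is at least the height of the horizontal part of $\tau^*[0]$ with respect to $\overline A_\infty$. This is $d$ times the Fubini--Study height of $t_0$, which is at least $d\log|t_0|$.
\end{proof}

\begin{lemma}\label{LemmaSplit}
There is a smooth splitting $j$ of $\Ecal\to\Lcal$ over $\Ccal(\C)$, compatible with complex conjugation, with $\|\bar\partial j\|^2\ll d\,m\,n$.
\end{lemma}

\begin{proof}
Fix a smooth function $\Phi:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define functions of $t\in\Pro^1(\C)$ by
$$
\chi_i'=\begin{cases}\Phi(\mu\log|t|)&\mbox{if }\alpha_i<2\mu,\\ \Phi(1+\mu\log|t|)&\mbox{otherwise,}\end{cases}
\qquad\chi''=\Phi\big(-\delta\log(2|t/t_0-1|)\big),
$$
and put $\chi_i=\chi_i'+(z_i-1)\chi''$. Since $|t_0|\ge e^{1+1/\mu}$, the smooth function $\chi_i$ equals $0$ near $0$, equals $z_i$ near $t_0$, and equals $1$ near $\infty$. By \eqref{EqnBases}, the formula $j(1)=e_0+\sum_i\chi_iw_ie_i$ defines a smooth splitting. The function $|w_i|=|t+1|^{\gamma_i}|t|^{-\beta_i}$ only depends on $t$, and the $L^2$-norm of $1$-forms is conformally invariant. Therefore
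$$
\|\bar\partial j\|^2\ll d\,\frac n\mu\sum_i\int_\C|w_i|^2e^{2\Gamma}\left(|\nabla\chi_i'|^2+|z_i-1|^2|\nabla\chi''|^2\right).
$$
In polar coordinates one finds $\int|\nabla\chi_i'|^2\ll\mu$ and $\int|\nabla\chi''|^2\ll\delta$.

If $\alpha_i<2\mu$, then $\nabla\chi'_i$ is supported in $1\le|t|\le e^{1/\mu}$, where $|w_i|\le2|t|^{\alpha_i}\le2e^2$. Otherwise $\beta_i<2\mu$, and $\nabla\chi_i'$ is supported in $e^{-1/\mu}\le|t|\le1$, where $|w_i|\le2|t|^{-\beta_i}\le2e^2$. In both regions $\Gamma\ll1$.

The support of $\nabla\chi''$ lies in $\frac12e^{-1/\delta}\le|t/t_0-1|\le\frac12$. There we have $e^\Gamma\ll|t_0|^\nu$ and $|w_i|\ll\xi_i\theta_i|a|^{-\alpha_i}\le\xi_i\Theta$. By (H3),
$$
|z_i-1|\,|w_i|\,e^\Gamma\ll\Theta\,|t_0|^\nu\,|\xi_i-Y_i/N|\le(\mu/n)^{1/2}.
$$
So each integral is $O(\mu+\delta\mu/n)=O(\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropKey}]
Lemma \ref{LemmaBog} applies, by Lemmas \ref{LemmaDen} and \ref{LemmaSS}. Insert \eqref{EqnDegS} and the bounds of Lemmas \ref{LemmaDen}, \ref{LemmaL2} and \ref{LemmaSplit}, and divide by $d\,\delta$.
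\end{proof}

\section{Counting nearly rational fractional powers}\label{SecCount}

\begin{proof}[Proof of Theorem \ref{ThmCount}]
Implicit constants depend on $\epsilon$ and $\Theta_0$, and $Z$ is large in terms of them. Since $L>1$ we have $H\ge Z$. Suppose that $\#\Pcal\ge Z^{1/2+\epsilon}$.

\emph{Normalization.} If $(\beta,\gamma)$ is $\Theta$-rational for $(b,c)$, then $(1-\beta,1-\gamma)$ is $\Theta$-rational for $(b,c)$, and $(\gamma,\beta)$ is $\Theta$-rational for $(c,b)$. In both cases $\theta$ is replaced by $1/\theta$. These operations preserve the other hypotheses. So, keeping at least a quarter of $\Pcal$, we may assume that all pairs satisfy $\beta+\gamma\le1$ and $\alpha=\gamma-\beta>0$.

The number $\min\{\alpha,\beta\}$ lies between $Z^\epsilon/H$ and $1/L=Z/H$. Losing a factor $O(\log Z)$, we may also assume that $\mu\le\min\{\alpha,\beta\}<2\mu$ for all pairs, where
\begin{equation}\label{EqnMu}
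Z^\epsilon\le\mu H\le Z .
\end{equation}
As $|a|\le e^{H/Z}$, the number $t_0=b/a$ satisfies $H/2\le\log|t_0|\le H$.

\emph{The simultaneous approximation.} Put $m=\lceil24/\epsilon\rceil$ and $J=\lceil Z^{(1+\epsilon)/2}\rceil$. At least $mJ$ pairs remain. For each of them, Dirichlet's theorem gives an integer $1\le N\le J$ with $\|N\xi\|\le1/J$, where $\xi$ is as in \eqref{EqnTheta}. One value of $N$ serves at least $m$ pairs. Call them $(\beta_i,\gamma_i)$ for $1\le i\le m$. We get integers $Y_i$ with
$$
|\xi_i-Y_i/N|\le\frac1{NJ}.
$$

\emph{The parameters.} Choose positive rational numbers $\nu$ and $\delta$ with
$$
\Big|\nu\log|t_0|-\log(NJ)-\frac12\log(\mu H)+\log\log Z\Big|\le1,\qquad
\frac\epsilon8\log Z\le\delta H\le\frac\epsilon4\log Z .
$$
Then $\nu\log|t_0|\le3\log Z$, so $n=\nu+\delta$ satisfies
$$
\frac\epsilon8\log Z\le nH\le7\log Z,\qquad\frac n\delta\le\frac{56}\epsilon .
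$$
In particular $n<s\le\mu$. Condition (H1) follows, since $1-\gamma_i\ge\beta_i\ge\mu$ and the coordinates of the pairs lie in $[s,1-s]$. Condition (H2) holds by hypothesis. Condition (H3) holds because
$$
\Theta\,|t_0|^\nu\,|\xi_i-Y_i/N|\le\frac{e\,\Theta_0\,(\mu H)^{1/2}}{\log Z}\le\Big(\frac{\mu H}{7\log Z}\Big)^{1/2}\le\Big(\frac\mu n\Big)^{1/2}.
$$

\emph{The contradiction.} We apply Proposition \ref{PropKey}. By the choice of $m$, $\nu$ and $\delta$, its left side is at least
$$
\log N+\log J+\frac12\log(\mu H)-\frac\epsilon4\log Z-O(\log\log Z).
$$
On the right side, $\nu+\max_i\alpha_i\le2/L$, and Mertens's theorem gives $\log\Pi=\log(\mu/n)+O(1)$. Hence
$$
\log\Xi\le\log N+\log(\mu H)+O(1).
$$
By (H1) we have $\|\alpha_i\|,\|\beta_i\|,\|\gamma_i\|\ge\mu$. Lemma \ref{LemmaHalf} with $\eta=\epsilon^2/448$ gives
$$
\frac12\log\frac\mu n-\log\pi_i\le\eta\log Z+O(1).
$$
So the remaining terms on the right side add up to at most $(\epsilon/8)\log Z+O(1)$. The terms $\log N$ cancel, and by \eqref{EqnMu} we are left with
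$$
\log J\le\frac12\log(\mu H)+\frac{3\epsilon}8\log Z+O(\log\log Z)\le\Big(\frac12+\frac{3\epsilon}8\Big)\log Z+O(\log\log Z).
$$
For large $Z$ this contradicts the choice of $J$.
\end{proof}

\section{The Diophantine results}\label{SecApplications}

\subsection{Two logarithms}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
By symmetry assume $p\ge q$. Put $c=Ax^p$ and $b=By^q$, so that $H=\log X$. We must show that $Z=H/L\ll(1+T)^{2+\epsilon}$. Suppose instead that $Z\ge(1+T)^{2+\epsilon}$ and that $Z$ is large in terms of $A,B,\epsilon$.

First we bound $g=\gcd(p,q)$. We have $c/b=(A/B)\varrho^g$ with $\varrho\in\Q$ of logarithmic height at most $H/g$, and $H/g\ge\log2$. The standard bound for linear forms in logarithms \cite{Matveev} gives
$$
-\log|c/b-1|\ll_{A,B}\frac Hg\log(2g).
$$
The left side is at least $H/2$, since $Z$ is large. So $g\ll_{A,B}1$. This is our only use of linear forms in logarithms; when $A=B$ one can factor $c-b$ instead.

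Every pair $(\beta,\gamma)=(j/q,i/p)\in[0,1]^2$ is $AB$-rational, with $\xi=x^i/y^j$ and $\theta=A^\gamma B^{-\beta}$. Put
$$
U=\frac{pq}{10L}=\frac Z{10T}\ge\frac1{10}Z^{(1+\epsilon)/(2+\epsilon)}.
$$
Define $\epsilon'\in(0,1/8)$ by $(1+\epsilon)/(2+\epsilon)=1/2+4\epsilon'$, and let $s=Z^{\epsilon'}/H$. Note that $sL=Z^{\epsilon'-1}$ is small.

There are exactly $g\lfloor U/g\rfloor=U+O(1)$ pairs of integers $(i,j)$ with
$$
0\le j<q,\qquad0<iq-jp\le U .
$$
They satisfy $0<\gamma-\beta\le1/(10L)$. We discard three classes of them.
\begin{itemize}
\item[(i)] Those with $j=0$. There are at most $U/q\le U/2$ of these.
\item[(ii)] Those with $\gamma-\beta<s$. There are at most $spq=10sLU$ of these.
\item[(iii)] Those with $0<\beta<s$ or $\beta>1-1/(5L)$. This leaves at most $q/(4L)$ values of $j$, each with at most $U/q+1$ values of $i$. So there are at most $U/4+3U/p$ of these.
\end{itemize}
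Since $p^2\ge pq\ge U$, the number $p$ is large, and at least $U/5$ pairs remain. They satisfy $s\le\beta<\gamma\le1-1/(10L)\le1-s$.

We have $p,q\le2H$. So each pair is within $s$, in both coordinates, of at most $(4Z^{\epsilon'}+1)^2$ pairs. We can therefore select a set $\Pcal$ as in Theorem \ref{ThmCount}, for the parameter $\epsilon'$, with
$$
\#\Pcal\gg UZ^{-2\epsilon'}\gg Z^{1/2+2\epsilon'}.
$$
For large $Z$ this contradicts that theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroProduct}]
If $|a|\ge X/2$, then $H\le L$. If $T\le1$, then $H\ll L$ by Theorem \ref{ThmMain}. In the remaining case $H\le2p\log x$ and $H\le2q\log y$, so $1<T\le4(\log x\log y)/H$. Theorem \ref{ThmMain} gives $H\ll LT^{2+\epsilon}$, and hence $H^3\ll L(\log x\log y)^{2+\epsilon}$.
\end{proof}

\subsection{Consequences for Pillai's equation}

\begin{proof}[Proof of Corollary \ref{CoroPillai}]
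Here $L$ is fixed and $H\asymp p\log x\asymp q\log y$. Theorem \ref{ThmMain} gives $H\ll(1+T)^{2+\epsilon}$. If $T\le1$, then $H$ is bounded, and so are $x,y,p,q$. Otherwise $p\log x\ll((\log x)/q)^{2+\epsilon}$, which gives $pq^2\ll(\log x)^{1+\epsilon}$. The second bound is symmetric.

If $\log x^p\le(pq)^{2-\epsilon}$, then $T\ll H^{(1-\epsilon)/(2-\epsilon)}$. Since $(2+\epsilon)(1-\epsilon)<2-\epsilon$, the inequality $H\ll(1+T)^{2+\epsilon}$ bounds $H$.
\end{proof}

\subsection{Any number of logarithms}

\begin{proof}[Proof of Theorem \ref{ThmSeveral}]
We may assume $\epsilon<1$. Suppose that $Z=H/L\ge(\Omega_b+\Omega_c+\Omega^{2/3})^{1+\epsilon}$ and that $Z$ is large in terms of $r$ and $\epsilon$. Put $\epsilon'=\epsilon/6$ and $s=Z^{\epsilon'}/H$, and choose a rational number $s'\in[s,2s]$.

Let $k_i=\lceil\log^*x_i\rceil$. There are at least $Z^{1-\epsilon'}/4$ multiples $\gamma$ of $s'$ in $[0,1/(2L)]$. Sort them according to the intervals of length $1/k_i$ that contain the numbers $\{\gamma e_i\}$, for $1\le i\le r$. There are at most $2^r\Omega_c$ classes. Take a largest class and subtract its least element from the others. This gives a set $\Pcal_c$ of multiples of $s'$ in $[s,1/(2L)]$ with
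$$
\|\gamma e_i\|\le1/k_i\quad(\gamma\in\Pcal_c,\ 1\le i\le r),\qquad\#\Pcal_c\gg_rZ^{1-\epsilon'}/\Omega_c .
$$
The last quantity is large, since $\Omega_c\le Z^{1/(1+\epsilon)}$. Construct $\Pcal_b$ in the same way, using $k_i'=\lceil\log^*y_i\rceil$ and the exponents $f_i$.

Round the exponents $\gamma e_i$ and $\beta f_i$ to the nearest integers. This shows that every pair in $\Pcal_b\times\Pcal_c$ is $\Theta$-rational, with
$$
\Theta=\prod_ix_i^{1/k_i}y_i^{1/k_i'}\le e^{2r}.
$$
Let $\Pcal$ be the set of these pairs with $\beta\ne\gamma$. It satisfies the hypotheses of Theorem \ref{ThmCount} for the parameter $\epsilon'$. As $\Omega\le Z^{3/(2+2\epsilon)}\le Z^{3/2-3\epsilon/4}$, we have
$$
\#\Pcal\gg_rZ^{2-2\epsilon'}/\Omega\ge Z^{1/2+2\epsilon'}.
$$
For large $Z$ this is a contradiction.
\end{proof}

\section{Remarks on the remaining gap}\label{SecRemarks}

The exponent $1/2$ in Theorem \ref{ThmCount} is the difference of two terms. The closeness required in (H3) is relaxed by a factor of about $(\mu H)^{1/2}$, which is a gain. On the other hand, each class is divisible at only half of the primes, while the common denominator $\Xi$ has to contain all of them, and $\Pi$ has size about $\mu H$. If the bound in Theorem \ref{ThmCount} could be lowered to $Z^\epsilon$, the same deduction would give Pillai's conjecture in every range $\log x^p\le(pq)^{O(1)}$. We do not know how to do this.

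Our saving over \eqref{EqnBaker} disappears when $|c-b|$ is as large as a fixed power of $c$, because of the restriction $|\gamma-\beta|\le1/L$. So the results do not improve the known bounds for the $abc$ conjecture for general triples. The inequality \eqref{EqnSum}, and with it the special case of Vojta's conjecture formulated in \cite{PastenVojta}, remains open.

\end{document}
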